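\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ham}{\operatorname{Ham}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Nonformality and monotone symplectic manifolds]
{Homotopy types and nonformality of monotone symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every closed symplectic manifold $Y$ and every $r$, we construct a
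closed monotone symplectic manifold with an $r$-connected map to the
product of $Y$ and finitely many copies of $\CP^\infty$. Thus every
closed symplectic manifold is a homotopy retract of a monotone one with
the same fundamental group. The monotone manifold is a bundle of toric
Fano manifolds over a branched cover. Its symplectic form comes from an
almost flat Hamiltonian connection, which we obtain from Banyaga's
perfectness theorem. The cover has nonzero degree, so Massey pairings
transfer to the total space. In particular, simply connected monotone
symplectic manifolds need not be formal.
\end{abstract}
\maketitle

\section{Introduction}
A closed symplectic manifold $(M,\Omega)$ is \emph{monotone} if
$[\Omega]=c_1(M)$ in real cohomology. The K\"ahler examples are the Fano
manifolds, which are simply connected and formal~\cite{DGMS}. Lindsay
and Panov record the problem of determining how far monotone manifolds
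can differ from Fano manifolds~\cite[Section~1]{LP}. Reznikov's twistor
spaces~\cite{Rez}, studied by Fine and Panov~\cite{FP}, have infinite
fundamental group, but their universal covers are homotopy equivalent
to flag manifolds. Without monotonicity, Lupton and Oprea asked whether
simply connected closed symplectic manifolds are formal~\cite{LO}.
Babenko and Taimanov gave counterexamples in dimensions at least
ten~\cite{BT}, and Fern\'andez and Mu\~noz gave one in dimension
eight~\cite{FM}. To our knowledge, the monotone case of this question
has remained open. We answer it negatively. More generally, we show
that in any fixed range of degrees monotonicity does not restrict the
homotopy type of a symplectic manifold, once extra generators of
degree two are allowed.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed symplectic manifold and let $r\geq2$. There are a
closed monotone symplectic manifold $M$, an integer $D$ and an
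$r$-connected map
\begin{equation}\label{eq:main}
 M\longrightarrow Y\times(\CP^\infty)^D .
\end{equation}
In particular, $\pi_1(M)\cong\pi_1(Y)$, and $Y$ is a homotopy retract
of $M$ when $r\geq\dim Y$.
\end{theorem}

After replacing $Y$ by $Y\times\CP^r$, we construct maps
\begin{equation}\label{eq:factor}
 M\xrightarrow{\ p\ }X\xrightarrow{\ f\ }Y .
\end{equation}
The map $f$ is an iterated double cover branched along Donaldson
hypersurfaces. It preserves homotopy groups below the middle
dimension. The map $p$ is a bundle whose fiber is a power of a toric
Fano manifold $F$. In algebraic geometry, the image of a Fano manifold
under a smooth morphism is Fano~\cite{KMM}. No such condition is
imposed on $X$ here.

For the symplectic form we choose a circle action on $F$ whose
anticanonically normalized Hamiltonian has positive mean $\mu$. Each
factor $F$ then adds a positive class from the base to $c_1(M)$. We
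can use this class if the curvature of the bundle is small compared
with $\mu$. Over a curve of large genus, Banyaga's theorem makes the
curvature zero. On a branched cover of projective space, we confine
it to a $\delta$-neighborhood of a subspace of real codimension four,
where it has size $O(\delta^{-2})$. Its mean size is therefore
$O(\delta^2)$. A fiber product of many unitary translates turns this
into a pointwise bound.

\begin{corollary}\label{cor:nonformal}
There is a closed simply connected monotone symplectic manifold $M$
with classes $A,B\in H^3(M)$ and $W\in H^{\dim M-8}(M)$ such that
$\langle A,B,B\rangle$ is defined and
\begin{equation}\label{eq:period}
 \langle\mathfrak nW,[M]\rangle=1
 \qquad\text{for every }\mathfrak n\in\langle A,B,B\rangle .
\end{equation}
Hence $M$ is not formal over $\R$ or $\Q$, and no compact K\"ahler
manifold has its rational homotopy type.
\end{corollary}

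The transfer step in the proof of Corollary~\ref{cor:nonformal}
follows Bazaikin's construction of a nonformal manifold
with holonomy $\mathrm{Spin}(7)$~\cite{Baz}. He starts from a known
nonformal manifold, obtains the required geometry using an auxiliary
factor and an involution, and transfers a Massey pairing along a map
of nonzero degree. We adapt his transfer formula to~\eqref{eq:factor}.
Earlier transfer results are due to Taylor~\cite{Taylor} and to
Milivojevi\'c, Stelzig and Zoller~\cite{MSZ}. Several geometric
ingredients are also known. Up to normalization, $\mu$ is Polterovich's
mixed action--Maslov invariant~\cite{Pol}, which Entov and Polterovich
related to the barycenter of the moment polytope~\cite{EP}. Entov
studied commutator length in Hamiltonian groups through bundles over
surfaces~\cite{Entov}. Gompf used covers branched along Donaldson
hypersurfaces in~\cite{Gompf}. The new steps are the almost flat
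connection of Section~\ref{sec:almostflat} and its use to obtain
monotonicity. The proof gives no explicit bound on $\dim M$.

Section~\ref{sec:transfer} proves the transfer formula.
Sections~\ref{sec:fiber} and~\ref{sec:almostflat} construct the fiber
and the connection, and Section~\ref{sec:cover} constructs $X$.
Theorem~\ref{thm:main} and Corollary~\ref{cor:nonformal} are proved in
Section~\ref{sec:final}. Appendix~\ref{sec:period} computes the Massey
pairing that we transfer.

Closed manifolds are assumed connected. Cohomology is real unless
other coefficients are shown. A map is $r$-connected if it is bijective
on $\pi_i$ for $i<r$ and surjective on $\pi_r$. Projective spaces carry
the quotient metric of the unit sphere, $h$ is the hyperplane class,
and $[T]$ is the projective map induced by an injective linear map $T$.

\section{Massey products under a fibration}\label{sec:transfer}
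Let $\alpha,\beta,\gamma$ be closed forms with $\alpha\beta=du$ and
$\beta\gamma=dv$. With the convention of~\cite{Baz}, their triple
product consists of the classes of
\begin{equation}\label{eq:massey}
 \alpha v+(-1)^{\deg\alpha+1}u\gamma
\end{equation}
for all choices of $u$ and $v$. Two such classes differ by an element
of the ideal generated by $[\alpha]$ and $[\gamma]$. If a manifold is
formal over $\Q$, it is formal over $\R$, and then every defined triple
product contains zero~\cite{DGMS}.

The next statement is a fibered version of
\cite[Lemma~2.1 and Proposition~2.2]{Baz}.

\begin{proposition}\label{prop:transfer}
Let $f:X\to Y$ be a map of degree $d$ between closed oriented
manifolds. Let $p:M\to X$ be an oriented bundle with closed
even-dimensional fiber, and let $\xi\in H^*(M)$ restrict to a top-degree
class of integral one on the fiber. Suppose $a,b,c,w\in H^*(Y)$ satisfy
\[
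 ab=bc=aw=cw=0,
\]
and let $\mathfrak m\in\langle a,b,c\rangle$. Let $A,B,C$ be the
pullbacks of $a,b,c$ to $M$, and put $W=(p^*f^*w)\,\xi$. Then
\[
 \langle\mathfrak nW,[M]\rangle=d\,\langle\mathfrak mw,[Y]\rangle
 \qquad(\mathfrak n\in\langle A,B,C\rangle).
\]
\end{proposition}
\begin{proof}
Pulling back the primitives shows that $p^*f^*\mathfrak m$ belongs to
$\langle A,B,C\rangle$. For this element the formula follows by
integration along the fiber and the definition of degree. Since
$AW=CW=0$, all other elements have the same product with $W$.
\end{proof}

\section{The fiber and its flat bundles}\label{sec:fiber}

\subsection{Connection forms}
Let $p:E\to B$ be a smooth bundle with closed symplectic fiber
$(F,\omega_F)$ and symplectic transition maps. Write $T^vE$ for the
vertical tangent bundle. A \emph{connection form} is a closed two-form
$\tau$ on $E$ that restricts to $\omega_F$ on each fiber. At $z\in E$,
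the $\tau$-orthogonal complement of $T^v_zE$ projects isomorphically to
$T_{p(z)}B$. Restricting $\tau$ to this complement gives a two-form
$R_\tau(z)$ on $T_{p(z)}B$, which we call the
\emph{curvature}; see~\cite{GLS}. We call $\tau$ \emph{flat} if
$R_\tau=0$.

Three properties follow directly from the definition. Curvature
commutes with pullback along maps to $B$. On a fiber product over $B$,
the sum of connection forms has curvature
\begin{equation}\label{eq:additive}
 R_{\tau_1+\tau_2}(z_1,z_2)=R_{\tau_1}(z_1)+R_{\tau_2}(z_2).
\end{equation}
Finally, for a two-form $\beta$ on $B$ there is an orthogonal splitting
\begin{equation}\label{eq:splitting}
 (TE,\tau+p^*\beta)\cong(T^vE,\omega_F)\oplus(p^*TB,R_\tau+\beta).
\end{equation}

\subsection{A toric fiber}
Fix $r\geq2$ and put $y=x_1+\dots+x_{r+1}$ on $\R^{2r}$. Let
$(F,\omega_F)$ be the toric manifold with moment polytope
\[
 \Delta=\{x\in\R^{2r}:\ x_i\geq-1\text{ for all }i,\quad
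 x_1+\dots+x_{2r}\leq1,\quad y\geq-1\},
\]
where circles have period one. It is the blowup of $\CP^{2r}$ along a
linear $\CP^{r-1}$, and hence a $\CP^r$-bundle over $\CP^r$. Thus
\begin{equation}\label{eq:piF}
 \pi_1(F)=0,\qquad\pi_2(F)=\Z^2,\qquad\pi_i(F)=0\quad(3\leq i\leq2r).
\end{equation}
Omitting the last inequality gives a simplex with barycenter zero, and
$y<-1$ on the part removed from that simplex. The mean of $y$ over
$\Delta$ is therefore a number
\[
 \mu>0 .
\]
The function $y$ generates a Hamiltonian circle action on $F$.

Let $S\to\CP^m$ be the principal circle bundle with a connection
one-form $\theta$ satisfying $[d\theta]=h$. Up to reversing the action,
this is the Hopf bundle. Put $E=(S\times F)/S^1$. We choose the sign of
the action on $F$ so that $\omega_F+d(y\theta)$ descends to $E$.

\begin{lemma}\label{lem:class}
The form $\tau_0=\omega_F+d((y-\mu)\theta)$ is a connection form on
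$E$, and
\begin{equation}\label{eq:class}
 c_1(T^vE)=[\tau_0]+\mu h .
\end{equation}
For every smooth curve $C\subset\CP^m$, we have
$\int_{E|_C}\tau_0^{2r+1}=0$.
\end{lemma}
\begin{proof}
Every facet of $\Delta$ has an equation $\langle v,x\rangle=-1$, with
$v$ its primitive inward normal. Hence the equivariant symplectic
class, taken with the moment map onto $\Delta$, is the sum of the
equivariant classes of the toric divisors. This sum is the equivariant
first Chern class of $F$. Thus $\omega_F+d(y\theta)$ represents
$c_1(T^vE)$, which gives~\eqref{eq:class}.

The curvature of $\tau_0$ is $(y-\mu)d\theta$. The moment map sends
Liouville measure to Lebesgue measure on $\Delta$, so this curvature
has mean zero on each fiber. The last assertion follows.
\end{proof}

\subsection{Flat bundles over curves}
Banyaga proved that, for a closed symplectic manifold $F$, the
universal cover $\widetilde{\Ham}(F)$ of the Hamiltonian group is a
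perfect group~\cite{Ban}. Our circle action defines an element
$\lambda\in\pi_1\Ham(F)\subset\widetilde{\Ham}(F)$. Fix $g_0\geq1$ such
that $\lambda$ is a product of $g_0$ commutators. This number does not
depend on $m$.

\begin{lemma}\label{lem:flat}
Let $C\subset\CP^m$ be a smooth connected curve of degree $e$ and genus
$g\geq g_0e$. Then $E|_C$ has a flat connection form cohomologous
to $\tau_0$.
\end{lemma}
\begin{proof}
The bundle $E|_C$ is obtained from trivial bundles over a disc and its
complement by clutching with $\lambda^{\pm e}$. Each of $\lambda^e$ and
$\lambda^{-e}$ is a product $\prod_{i=1}^g[\tilde a_i,\tilde b_i]$ in
$\widetilde{\Ham}(F)$. The images of $\tilde a_i,\tilde b_i$ in
$\Ham(F)$ satisfy the surface relation, so they define a bundle
$E'=(\widetilde C\times F)/\pi_1(C)$. The form $\omega_F$ descends to a
flat connection form $\tau'$ on $E'$.

The complement of the disc retracts to a wedge of $2g$ circles. Paths
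representing $\tilde a_i,\tilde b_i$ trivialize $E'$ over this
complement. In that trivialization, parallel transport around the
boundary is a loop representing the product of commutators, as
in~\cite{Milnor}. For the appropriate sign, $E'$ and $E|_C$ thus have
homotopic clutching loops in $\Ham(F)$. We identify them by a smooth
fiberwise symplectomorphism.

Since $H^1(F)=0$, we have $[\tau']=[\tau_0]+ch$ on $E|_C$ for some
$c\in\R$. Flatness and Lemma~\ref{lem:class} give
\[
 0=\int_{E|_C}(\tau')^{2r+1}=(2r+1)\,c\,e\int_F\omega_F^{2r}.
\]
Hence $c=0$.
\end{proof}

\section{The almost flat connection}\label{sec:almostflat}
Fix $n\geq2$ and $m\geq\max(n,2g_0+3)$. We extend the flat connection
of Lemma~\ref{lem:flat} to $\CP^m$ and estimate its curvature through a
branched covering.

\subsection{The squaring map}
Let
\[
 q:\CP^m\to\CP^m,\qquad q[w_0:\dots:w_m]=[w_0^2:\dots:w_m^2].
\]
Choose a line $\Lambda$ that meets the coordinate hyperplanes in $m+1$
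distinct points. Then $q$ is transverse to $\Lambda$, so
$C=q^{-1}(\Lambda)$ is a smooth complete intersection of $m-1$
quadrics. It is connected of degree $2^{m-1}$. By adjunction its genus
is $1+2^{m-2}(m-3)\geq2^{m-1}g_0$, so Lemma~\ref{lem:flat} applies.

\begin{lemma}\label{lem:tau}
There are a connection form $\tau$ on $E$ with $[\tau]=[\tau_0]$ and a
continuous function $\chi\geq0$ on $\CP^m$, vanishing near $\Lambda$,
such that
\begin{equation}\label{eq:curvature}
 |R_\tau(z)(u,v)|\leq\chi(q(x))\,|dq(u)|\,|dq(v)|
\end{equation}
for all $x\in\CP^m$, $z\in E_x$ and $u,v\in T_x\CP^m$.
\end{lemma}
\begin{proof}
Over a tubular neighborhood $U'$ of $C$, the bundle $E$ is the pullback
of $E|_C$. Pulling back the form of Lemma~\ref{lem:flat} gives a flat
connection form $\tau_0+d\alpha$ on $E|_{U'}$. Choose a function $b$ on
the base, supported in $U'$ and equal to one on an open set
$U\supset C$. Since $d\alpha$ vanishes on the fibers,
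$\tau_1=\tau_0+d(b\alpha)$ is a connection form on $E$. It is flat
over $U$.

We next remove the curvature in the directions killed by $dq$. Let
$0<\epsilon<1/(m+1)$. Choose a smooth $\rho:[0,1]\to[0,1]$ that vanishes
near zero and equals one on $[\epsilon,1]$, and set
\[
 \kappa[w]=\bigl[\rho(|w_0|^2/|w|^2)\,w_0:\dots:
 \rho(|w_m|^2/|w|^2)\,w_m\bigr].
\]
The largest coordinate is unchanged, so $\kappa$ is a smooth self-map
of $\CP^m$. The same formula lifts $\kappa$ equivariantly to the Hopf
bundle, and hence to a bundle map $\hat\kappa:E\to E$. Deforming $\rho$
linearly to $1$ shows that $\hat\kappa$ is homotopic to the identity.
Put $\tau=\hat\kappa^*\tau_1$, so that $[\tau]=[\tau_0]$.

Work in a chart $w_i=1$, on the polydisc where all $|w_j|\leq1$. These
polydiscs cover $\CP^m$. Near $w_j=0$, the $j$th entry of $\kappa$
vanishes, and the others depend on $w_j$ only through $|w_j|^2$. The
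derivative of $\kappa$ in the $w_j$-plane thus vanishes on $w_j=0$ and
is $O(|w_j|)$. In this chart $dq(u)=(2w_ju_j)_j$. It follows that
$|d\kappa(u)|\leq c_0|dq(u)|$ on $\CP^m$ for some constant $c_0$. Since
$R_{\tau_1}$ is bounded,~\eqref{eq:curvature} holds with a constant in
place of $\chi$.

As $\epsilon\to0$, the map $\kappa$ tends uniformly to the identity.
Choose $\epsilon$ with $\kappa(C)\subset U$. Then $\tau$ is flat over a
neighborhood of $q^{-1}(\Lambda)$. By compactness, this neighborhood
contains the preimage of a neighborhood of $\Lambda$. We may therefore
cut the constant off to zero near $\Lambda$.
\end{proof}

\subsection{Contraction and averaging}
For an injective linear map $T:\C^{n+1}\to\C^{m+1}$, define a
continuous function on $\CP^n$ by
\[
 \Phi_T=(\chi\circ[T])\,\|d[T]\|^2 .
\]

\begin{lemma}\label{lem:average}
For every $\varepsilon>0$ there are injective linear maps
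$T_1,\dots,T_L:\C^{n+1}\to\C^{m+1}$ such that
\begin{equation}\label{eq:average}
 \frac1L\sum_{\ell=1}^L\Phi_{T_\ell}<\varepsilon
 \qquad\text{on }\CP^n,
\end{equation}
and any $n+1$ of their $L(m+1)$ coordinate functions are linearly
independent.
\end{lemma}
\begin{proof}
Write $z=(z',z'')\in\C^2\oplus\C^{n-1}$. Choose a linear isometric
embedding $\iota:\C^{n+1}\to\C^{m+1}$ that maps the line $z''=0$ onto
$\Lambda$. For $0<\delta<1$, put $T(z)=\iota(z',\delta z'')$. If $z$ and
$v$ are orthogonal unit vectors, then
\[
 |d[T](v)|\leq|Tv|/|Tz|\leq\delta^{-1}.
\]
Since $\chi$ vanishes near $\Lambda$, there is $c>0$, independent of
$\delta$, such that $\chi([Tz])=0$ whenever $\delta|z''|<c|z'|$. Thus
$\Phi_T$ is supported in $\{|z'|\leq\delta|z|/c\}$. This is a tube
around a subspace of real codimension four, and its volume is
$O(\delta^4)$. The mean of $\Phi_T$ is therefore $O(\delta^2)$. Fix
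$\delta$ so that it is less than $\varepsilon/2$.

For $g\in\mathrm U(n+1)$ we have $\Phi_{Tg}=\Phi_T\circ[g]$. At every
point of $\CP^n$, the Haar average of $\Phi_{Tg}$ equals the mean of
$\Phi_T$. By uniform continuity, this average is approximated uniformly
on $\CP^n$ by a Riemann sum with rational weights of total one. Allowing
repetitions, we obtain maps $T_\ell=Tg_\ell$
satisfying~\eqref{eq:average}. That inequality is an open condition on
$(T_1,\dots,T_L)$, and linear independence holds on a dense set. A
small perturbation gives both properties.
\end{proof}

\section{The branched cover and its symplectic form}\label{sec:cover}
Let $(Y,\omega)$ be a closed symplectic manifold of dimension
$2n\geq4$. After perturbing and rescaling $\omega$, choose a Hermitian
line bundle $\LL_0$ with a connection of curvature $-2\pi i\omega$. Fix
a compatible almost complex structure $J$. For a large integer $k$, put
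$\LL=\LL_0^k$. All norms on $Y$ are taken in the metric
$k\omega(\cdot,J\cdot)$. Constants are independent of $k$, and we omit
$k$ from the notation for sections.

\subsection{Asymptotically holomorphic sections}
A sequence of sections $\sigma$ of $\C^j\otimes\LL^2$ is
\emph{asymptotically holomorphic} if
\[
 |\sigma|,\ |\nabla\sigma|,\ |\nabla^2\sigma|=O(1),\qquad
 |\bar\partial\sigma|,\ |\nabla\bar\partial\sigma|=O(k^{-1/2}).
\]
A section is \emph{$\eta$-transverse} if $\nabla\sigma$ has a right
inverse of norm at most $1/\eta$ wherever $|\sigma|<\eta$. A
perturbation of $C^1$-size less than $\eta/2$ leaves it
$\eta/2$-transverse. For $j>n$, the condition means that
$|\sigma|\geq\eta$ everywhere.

\begin{theorem}[{Donaldson~\cite{Don}, Auroux~\cite[Theorem~2]{Aur}}]
\label{thm:DA}
Given an asymptotically holomorphic sequence $\sigma$ and $\epsilon>0$,
there are $\eta>0$ and an asymptotically holomorphic sequence $\sigma'$
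such that, for all large $k$, the section $\sigma'$ is $\eta$-transverse
and $\|\sigma'-\sigma\|_{C^1}<\epsilon$.
\end{theorem}

Given a section $s$ of $\C^{n+1}\otimes\LL^2$ and linear maps
$T_1,\dots,T_L:\C^{n+1}\to\C^{m+1}$, list the components of
$T_1s,\dots,T_Ls$ as $s_1,\dots,s_N$, where $N=L(m+1)$. For a nonempty
set $I\subset\{1,\dots,N\}$, put $s_I=(s_j)_{j\in I}$.

\begin{lemma}\label{lem:sections}
There are injective maps $T_1,\dots,T_L$, a number $\eta>0$ and an
asymptotically holomorphic sequence $s$ with the following properties
for large $k$. The section $s$ has no zeros, every $s_I$ is
$\eta$-transverse, and the maps $\phi_\ell=[T_\ell s]:Y\to\CP^m$ satisfy
\begin{equation}\label{eq:small}
 \sum_{\ell=1}^L(\chi\circ\phi_\ell)\,\|d\phi_\ell\|^2
 \leq\frac{L\mu}6 .
\end{equation}
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:DA} to the zero section of
$\C^{n+1}\otimes\LL^2$ and multiply by a constant. We obtain a sequence
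$s^0$ with $|s^0|\geq2$ and $|\nabla s^0|\leq K$. If
$\|s-s^0\|_{C^1}<1$, then the map $[s]:Y\to\CP^n$ is defined and
$\|d[s]\|\leq|\nabla s|/|s|\leq K+1$. Choose the $T_\ell$ by
Lemma~\ref{lem:average}, with $\varepsilon=\mu/(6(K+1)^2)$. The chain
rule gives~\eqref{eq:small} for every such $s$.

If $|I|\leq n+1$, the linear map $s\mapsto s_I$ has a constant right
inverse. Theorem~\ref{thm:DA} therefore makes $s_I$ uniformly transverse
by an arbitrarily $C^1$-small change of $s$. Starting from $s^0$, treat
these finitely many sets $I$ in turn. Choose each change small enough
to preserve the earlier conditions and to keep the total change less
than one. Let $\eta$ be the smallest resulting constant. Every larger
$I$ contains a subset of size $n+1$, so $|s_I|\geq\eta$ everywhere.
\end{proof}

\subsection{The symplectic form}
Let $V$ be the total space of $\LL^{\oplus N}\to Y$. Define the compact
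set
\begin{equation}\label{eq:X}
 X=\{(x,w_1,\dots,w_N)\in V:\ w_j^2=s_j(x)\text{ for all }j\},
\end{equation}
with projection $f:X\to Y$. The sign changes of the $w_j$ are commuting
involutions of $X$, and their quotient is $Y$.

The connection splits a tangent vector $u$ of $V$ into its projection
$\bar u\in TY$ and its vertical part $u^v$. Let $J_V$ act by $J$ on
$\bar u$ and by $i$ on $u^v$. If $\vartheta_j$ is the angular connection
form of period $2\pi$ on the $j$th summand, then
\[
 d\Bigl(\tfrac12\sum_j|w_j|^2\vartheta_j\Bigr)
 =\omega_{\rm std}-\pi|w|^2k\omega .
\]
Here $\omega_{\rm std}$ is the standard symplectic form on vertical
parts. Thus, for every $t$, the form
\[
 \omega_V=(1-\pi t|w|^2)\,k\omega+t\,\omega_{\rm std}
\]
is closed and represents the pullback of $c_1(\LL)$. On $X$ we have
$|w|^2=\sum|s_j|=O(1)$. Fix $t>0$, independent of $k$, with
$\pi t|w|^2\leq\frac12$ on $X$, and put
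$\|u\|^2=|\bar u|^2+t|u^v|^2$. At points of $X$,
\begin{equation}\label{eq:tame}
 \omega_V(u,J_Vu)\geq\tfrac12\|u\|^2,\qquad
 |\omega_V(u,v)|\leq\|u\|\,\|v\| .
\end{equation}
For a two-form $\beta$, write $\|\beta\|$ for the supremum of
$|\beta(u,v)|$ over unit vectors $u,v$.

\begin{proposition}\label{prop:X}
For large $k$, the set $X$ is a transverse zero locus of dimension
$2n$, and $\omega_X=\omega_V|_X$ is symplectic. Moreover,
$\omega_X+\beta$ is nondegenerate for every two-form $\beta$ on a
tangent space of $X$ with $\|\beta\|\leq\frac13$.
\end{proposition}
\begin{proof}
The section $\Theta=(w_j^2-s_j)_j$ has derivative
\[
 \nabla\Theta(u)=(2w_ju^v_j-\nabla_{\bar u}s_j)_j .
\]
At a point of $X$, let $I=\{j:|s_j|<\eta/\sqrt N\}$. If $I$ is nonempty,
then $|s_I|<\eta$. We can prescribe the components of $\nabla\Theta(u)$
in $I$ by setting $u_j^v=0$ for $j\in I$ and choosing $\bar u$ with the
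right inverse of $\nabla s_I$. If $I$ is empty, take $\bar u=0$. For
$j\notin I$ we have $|w_j|^2\geq\eta/\sqrt N$, and we solve for $u_j^v$.
This gives a right inverse of $\nabla\Theta$ of norm $O(1)$.

For $u\in TX$, the bound on $\bar\partial s$ gives
$\nabla\Theta(J_Vu)=O(k^{-1/2})\|u\|$. Using the right inverse, for
large $k$ we find $v\in TX$ with $\|v-J_Vu\|\leq\frac1{10}\|u\|$.
By~\eqref{eq:tame},
\[
 (\omega_X+\beta)(u,v)\geq
 \bigl(\tfrac12-\tfrac1{10}-\tfrac13\cdot\tfrac{11}{10}\bigr)\|u\|^2
 =\tfrac1{30}\|u\|^2 .\qedhere
\]
\end{proof}

\subsection{Connectivity and degree}
The next estimate comes from the proofs of the Lefschetz theorems
in~\cite{Don,Aur}. We use it to obtain a symplectic version of the
connectivity theorem for algebraic branched covers; compare~\cite{FL}.
The \emph{index} of a possibly degenerate critical point is the number
of negative eigenvalues of its Hessian.

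\begin{lemma}\label{lem:index}
For large $k$, the function $G_I=\log|s_I|^2$ satisfies $|dG_I|>2$
where $0<|s_I|<\eta$. Each of its critical points has index at least
$n+1-|I|$.
\end{lemma}
\begin{proof}
Put $\sigma=s_I$. Where $0<|\sigma|<\eta$, transversality gives a vector
$u$ with $\nabla_u\sigma=\sigma$ and $|u|<1$. Then $dG_I(u)=2$.

At a critical point we therefore have $|\sigma|\geq\eta$, and
$\Re\langle\nabla_u\sigma,\sigma\rangle=0$ for all $u$. Applying this to
$u$ and $Ju$ gives $\langle\nabla_u\sigma,\sigma\rangle=O(k^{-1/2})|u|$.
The complex subspace $P=\{u:\partial_u\sigma\in\C\sigma\}$ has dimension
at least $n+1-|I|$, and it follows that $\nabla\sigma=O(k^{-1/2})$
on $P$.

Both $\nabla\bar\partial\sigma$ and $\nabla J$ are $O(k^{-1/2})$, so
$\nabla^2_{v,Ju}\sigma=i\nabla^2_{v,u}\sigma+O(k^{-1/2})$ for unit
vectors $u,v$. The curvature of $\LL^2$ is $-4\pi ik\omega$. Commuting
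the derivatives gives
\[
 \nabla^2_{u,u}\sigma+\nabla^2_{Ju,Ju}\sigma=-4\pi\sigma+O(k^{-1/2}).
\]
For a unit vector $u\in P$, the Hessian $H$ of $|\sigma|^2$ thus
satisfies
\[
 H(u,u)+H(Ju,Ju)=-8\pi|\sigma|^2+O(k^{-1/2})<0 .
\]
If $H\geq0$ on a real subspace $Q\subset P$, then $Q\cap JQ=0$, so
$\dim_\R Q\leq\dim_\C P$. Hence $H$ has at least $\dim_\C P$ negative
eigenvalues.
\end{proof}

From now on, fix $k$ large enough for the preceding statements.

\begin{proposition}\label{prop:connectivity}
The map $f:X\to Y$ is $n$-connected and has degree $\pm2^N$.
\end{proposition}
\begin{proof}
Let $\zeta$ be a $C^2$-small function on $Y$. By Lemma~\ref{lem:index}
and compactness, the critical points of each $G_I+\zeta$ lie in
$\{|s_I|\geq\eta\}$ and have index at least $n+1-|I|$. For generic
$\zeta$, jet transversality shows that they also avoid all the
submanifolds $\{s_j=0\}$. Fix such a $\zeta$ and consider the proper
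function
\[
 \Psi=e^\zeta\sum_{j=1}^N|w_j^2-s_j|^2\qquad\text{on }V .
\]
Since $\Theta$ vanishes transversely, a small sublevel set of $\Psi$ is
a tubular neighborhood of $X$.

Let $(x,w)\notin X$ be a critical point. Differentiating along the
fiber shows that, for each $j$, either $w_j=0$ or $w_j^2=s_j$. The set
$I=\{j:w_j^2\ne s_j\}$ is nonempty, and $w_j=0$ for $j\in I$. The terms
of $\Psi$ with $j\notin I$ vanish to second order. Hence $x$ is a
critical point of $G_I+\zeta$, and no $s_j$ vanishes at $x$.

In particular, $w_j\neq0$ for $j\notin I$. The equations $w_j^2=s_j$ for
$j\notin I$ therefore define a local submanifold with coordinates
$(x,(w_j)_{j\in I})$. On it,
\[
 \Psi=e^\zeta\Bigl(|s_I|^2-2\sum_{j\in I}\Re\langle w_j^2,s_j\rangle
 +\sum_{j\in I}|w_j|^4\Bigr).
\]
The Hessian of this restriction is the direct sum of the Hessian of
$e^\zeta|s_I|^2$ and $|I|$ forms of signature $(1,1)$. So the critical
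point has index at least $n+1$.

The critical points outside $X$ form a compact set, since they satisfy
$|w_j|^2\leq|s_j|$ and $\Psi\geq e^\zeta\eta^2$. A $C^2$-small
perturbation near this set makes $\Psi$ Morse outside $X$ and keeps the
index bound. Up to homotopy, $V$ is thus obtained from $X$ by attaching
cells of dimension at least $n+1$. The projection $V\to Y$ is a
homotopy equivalence, so $f$ is $n$-connected. In particular, $X$ is
connected.

By transversality, the sections $s_j$ that vanish at a point of $Y$ form
part of a local coordinate system, and $f$ squares those coordinates.
The ramification locus therefore has codimension two and connected
complement. On this complement $f$ is a covering with $2^N$ sheets, and
its Jacobian has constant sign.
\end{proof}

\section{Monotonicity, homotopy type and nonformality}\label{sec:final}

\subsection{Monotonicity}
The $m+1$ coordinates $w_j$ belonging to $T_\ell$ have no common zero on
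$X$, because $T_\ell s$ has no zeros. They define a map
$\psi_\ell:X\to\CP^m$ with $\psi_\ell^*\mathcal O(1)\cong f^*\LL$. Thus
\begin{equation}\label{eq:psi}
 \psi_\ell^*h=[\omega_X],\qquad q\circ\psi_\ell=\phi_\ell\circ f .
\end{equation}
For an integer $\nu\geq1$, let $p:M\to X$ be the fiber product of $\nu$
copies of each of the bundles $\psi_1^*E,\dots,\psi_L^*E$. Its fiber is
$F^{\nu L}$.

\begin{proposition}\label{prop:monotone}
For large $\nu$, the manifold $M$ has a monotone symplectic form
$\Omega$ for which the fibers of $p$ are symplectic.
\end{proposition}
\begin{proof}
Let $\tau_M$ be the sum of the $\nu L$ pullbacks of the form $\tau$ of
Lemma~\ref{lem:tau}. By~\eqref{eq:class} and~\eqref{eq:psi},
\begin{equation}\label{eq:vertical}
 c_1(T^vM)=[\tau_M]+\nu L\mu\,p^*[\omega_X].
\end{equation}
We have $|df(u)|\leq\|u\|$. Hence~\eqref{eq:additive},
\eqref{eq:curvature},~\eqref{eq:psi} and~\eqref{eq:small} give
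\[
 \|R_{\tau_M}(z)\|\leq\nu L\mu/6\qquad\text{for all }z\in M .
\]
Choose a closed two-form $\gamma$ on $X$ representing
$c_1(X,\omega_X)$. Neither $X$ nor $\gamma$ depends on $\nu$, so we may
take $\nu$ large enough that $\|\gamma\|\leq\nu L\mu/6$. Put
\[
 \Omega=\tau_M+p^*(\nu L\mu\,\omega_X+\gamma).
\]
In the splitting~\eqref{eq:splitting}, the horizontal part of $\Omega$
at $z$ is $\nu L\mu(\omega_X+\beta_z)$ with $\|\beta_z\|\leq\frac13$.
By Proposition~\ref{prop:X}, the forms $\omega_X+c\beta_z$ are
nondegenerate for $0\leq c\leq1$. Thus $\Omega$ is symplectic, and its
horizontal bundle is isomorphic to $p^*(TX,\omega_X)$ as a symplectic
vector bundle. Using~\eqref{eq:vertical}, we obtain
\[
 c_1(M,\Omega)=c_1(T^vM)+p^*[\gamma]=[\Omega].\qedhere
\]
\end{proof}

\subsection{The homotopy type}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the construction to $Y\times\CP^r$, so that $n\geq r$. By
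Proposition~\ref{prop:connectivity}, the composite
\[
 X\longrightarrow Y\times\CP^r\longrightarrow Y\times\CP^\infty
\]
is $r$-connected. Choose two toric line bundles whose Chern classes
form a basis of $H^2(F;\Z)$. The circle action lifts to them, so they
extend over $E$. Their pullbacks from the $\nu L$ factors define a map
\[
 M\longrightarrow X\times(\CP^\infty)^{2\nu L}
\]
over $X$. By~\eqref{eq:piF}, it is $(2r+1)$-connected on fibers, and
hence on total spaces. Composing the two maps gives~\eqref{eq:main}
with $D=2\nu L+1$. The manifold $M$ is monotone by
Proposition~\ref{prop:monotone}.

If $r\geq\dim Y$, the inclusion of $Y$ in $Y\times(\CP^\infty)^D$ lifts
up to homotopy along~\eqref{eq:main}. The lift is a right homotopy
inverse to the projection $M\to Y$.
\end{proof}

\subsection{Nonformality}
\begin{proof}[Proof of Corollary~\ref{cor:nonformal}]
Let $Y$ be the simply connected symplectic twelve-manifold of
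Appendix~\ref{sec:period}. Construct $M\to X\to Y$ with $n=6$ and
$r=2$. The base $X$ is simply connected by
Proposition~\ref{prop:connectivity}, and the fiber is simply connected
by~\eqref{eq:piF}. So $M$ is simply connected and monotone.

The appendix gives classes $a,b\in H^3(Y)$ and $w\in H^4(Y)$ satisfying
the hypotheses of Proposition~\ref{prop:transfer} with $c=b$ and
$\langle\mathfrak mw,[Y]\rangle=\pm1$. Since the fibers are symplectic,
a multiple of a power of $[\Omega]$ serves as the class $\xi$. Every
element of $\langle A,B,B\rangle$ then has the same pairing $\pm2^N$
with $W$. Rescaling $W$ gives~\eqref{eq:period}. Thus the product does
not contain zero and $M$ is not formal. The last assertion follows
from~\cite{DGMS}.
\end{proof}

By naturality, the retraction in Theorem~\ref{thm:main} also shows that
a Massey product of any order on $Y$ that does not contain zero pulls
back to one on $M$ that does not contain zero. This applies to the
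symplectic blowups with Massey products of arbitrarily large order
constructed in~\cite{BT2}.

\appendix
\section{The twelve-dimensional Massey period}\label{sec:period}
We compute a detecting class for one of the examples of~\cite{BT}.
The Kodaira--Thurston manifold $Z$ has a basis of invariant one-forms
$x_1,\dots,x_4$ with
\[
 dx_1=dx_2=dx_4=0,\qquad dx_3=x_1x_2,\qquad
 \int_Zx_1x_2x_3x_4=\pm1 .
\]
It embeds symplectically in $\CP^5\subset\CP^6$. The symplectic blowup
$Y$ of $\CP^6$ along $Z$ is simply connected~\cite{McDuff}. Its
exceptional divisor is a $\CP^3$-bundle over $Z$. Let $e$ be a Thom
two-form of this divisor, supported in a tubular neighborhood that
fibers over $Z$. For $j\geq1$, the product of $e^j$ with a form pulled
back from $Z$ extends by zero to $Y$.

The closed forms
\[
 a=ex_1,\qquad b=ex_2,\qquad w=ex_1x_4
\]
satisfy
\[
 ab=d(e^2x_3),\qquad b^2=0,\qquad aw=0,\qquad bw=-d(e^2x_3x_4).
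\]
By~\eqref{eq:massey}, the class $\mathfrak m=[e^3x_3x_2]$ belongs to
$\langle a,b,b\rangle$. The normal bundle of the exceptional divisor
restricts to $\mathcal O(-1)$ on each $\CP^3$, so $\int_{\CP^3}e^3=-1$.
Integration along the fibers gives
\[
 \langle\mathfrak mw,[Y]\rangle=\int_Ye^4x_3x_2x_1x_4=\pm1 .
\]

\end{document}
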